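# Whitney's extension theorem for arbitrary Denjoy–Carleman classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every non-quasianalytic log-convex weight sequence and every closed set $E\subseteq\mathbb R^n$, we characterize by explicit linear inequalities the jets on $E$ that extend to the corresponding Denjoy–Carleman class. There is no loss of regularity and no further hypothesis on the weight. In particular, a jet extends as soon as its two-point restrictions extend with a uniform bound. The characterization also covers weight functions and weight matrices, of both Roumieu and Beurling type. We then solve the extension problem with controlled loss of regularity for all these classes. This answers a question of Rainer and removes the moderate growth, strong log-convexity and concavity hypotheses from the known extension theorems.

## 1. Introduction

### 1.1. Setting

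We use the norm $|x|=\sum|x_i|$ on $\mathbb R^n$, with closed balls $B(a,d)$. Throughout, $E$ is closed and non-empty. A *jet* on $E$ is any family $F=(F^\alpha)_{\alpha\in\mathbb N^n}$ of real functions on $E$. A smooth $f$ *extends* $F$ if $F=j_Ef:=(\partial^\alpha f|_E)_\alpha$. We write $T_a^{<p}F$ for the Taylor polynomial of degree $<p$ at $a$, with $T_a^{<0}F=0$.

A *weight sequence* is a sequence $N_k=\nu_1\cdots\nu_k$, $N_0=1$, with $0<\nu_1\le\nu_2\le\dots\to\infty$. It is *non-quasianalytic* if $\ell:=\sum_j1/\nu_j<\infty$. Put
$$\|f\|_{N,\rho}=\sup_{x,\alpha}\frac{|\partial^\alpha f(x)|}{\rho^{|\alpha|}N_{|\alpha|}}.$$
The classical Whitney norm $|F|_{N,\rho}$ is the least $K\in[0,\infty]$ such that
$$|F^\alpha(b)-\partial^\alpha T_a^{<p}F(b)|\le K\rho^pN_p\frac{|b-a|^{p-|\alpha|}}{(p-|\alpha|)!}\qquad(a,b\in E,\ |\alpha|\le p).$$
The case $|\alpha|=p$ is the usual bound on $|F^\alpha|$.

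A *weight matrix* $\mathfrak N=(N^{(\xi)})_{\xi>0}$ is a family of weight sequences increasing in $\xi$. It is non-quasianalytic if all its members are. We use the following classes.

- The Roumieu class $\mathcal B^{\{\mathfrak N\}}$ consists of the $f$ with $\|f\|_{N,\rho}<\infty$ for some $N\in\mathfrak N$ and some $\rho>0$.
- The Beurling class $\mathcal B^{(\mathfrak N)}$ is defined with "all" in place of "some". Square brackets stand for either type.
- Imposing these conditions on each compact set separately defines $\mathcal E^{[\mathfrak N]}(\mathbb R^n)$.
- Doing the same with $|F|_{N,\rho}$ defines the space $\mathcal E^{[\mathfrak N]}(E)$ of *Whitney ultrajets*.

Constant families give the Denjoy–Carleman classes. The Braun–Meise–Taylor classes $\mathcal E^{[\omega]}$ are another special case (§6).

There are two basic problems.

1. Which jets on $E$ extend to a given class?
2. For which $\mathfrak M,\mathfrak N$ does every Whitney ultrajet of class $\mathfrak M$ extend to a function of class $\mathfrak N$?

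### 1.2. Previous results

See [R2] for a survey. For general $E$, Problem 1 has been solved only in cases where the answer is "all Whitney ultrajets".

- Bruna [Br] (see also [CC]) proved this when $N_k/k!$ is log-convex, $N$ has moderate growth ($N_{j+k}\le C^{j+k}N_jN_k$), and
$$\sum_{j\ge k}1/\nu_j=O(k/\nu_k).\tag{$\gamma_1$}$$
- Bonet, Braun, Meise and Taylor [BBMT] proved it for strong weight functions. Abanin [Ab] showed that for other weight functions it fails on every compact set.

For other weights, the descriptions I know concern a single point. See Carleman [Ca] and, for regular weights in one variable, Kiro [Ki].

For Problem 2 on general sets, the best results were the following.

- Chaumat and Chollet [CC] solved it for sequences $M,N$ such that $M_k/k!$ and $N_k/k!$ are log-convex and $M$ has moderate growth. Rainer and Schindl [RS2] treated Roumieu matrices under conditions of moderate growth type.
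- For concave $\omega$ and $\sigma(t)=o(t)$, Rainer and Schindl [RS3] showed that all Roumieu $\sigma$-ultrajets extend to $\mathcal E^{\{\omega\}}$ if and only if
$$\kappa_\omega(t):=\int_1^\infty\frac{\omega(tu)}{u^2}\,du=O(\sigma(t))\qquad(t\to\infty).\tag{S}$$
- In the Beurling case, Rainer [R1] proved extension under the same hypotheses, but with $u^2$ in (S) replaced by $u^{1+r}$ for some $r<1$. He asked whether (S) suffices.

More is known for a point [Cs, Pe, BMT, SV, NRS] and for convex sets [La].

### 1.3. The trace theorem

Fix a non-quasianalytic $N$. For $r\ge0$ and $d>0$ put
$$\delta(r)=\sum_{j\ge1}\frac1{\max(r,\nu_j)},\qquad r(d)=\min\{r\ge0:\delta(r)\le d\},$$
$$U_k(d)=N_k\prod_{j>k}\frac{\nu_j}{\max(r(d),\nu_j)}.$$
In §2 we give an explicit formula for numbers $w_k(d)$ that depend only on $N$, $k$ and $d$, and vanish for large $k$. They define the *weighted Taylor polynomials*
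$$P_{a,d}F(x)=\sum_\beta w_{|\beta|}(d)\,F^\beta(a)\frac{(x-a)^\beta}{\beta!}.$$
Let $[F]_{N,\rho}$ be the least $K\in[0,\infty]$ such that
$$|\partial^\alpha(P_{a,d}F-P_{b,t}F)|\le K\rho^{|\alpha|}U_{|\alpha|}(d)\quad\text{on }B(a,d/\rho)\cap B(b,t/\rho)\tag{W}$$
for all $\alpha$, all $a,b\in E$ and all $0<t\le d$. As in Whitney's theorem [Wh], each inequality involves finitely many coefficients of $F$ at two points.

Put $\Lambda=2^{12}$. In Theorem A, Corollary B and Theorem C, the constant $C$ depends only on $n$.

**Theorem A.** Let $N$ be a non-quasianalytic weight sequence and $\rho>0$.

1. Every smooth $f$ satisfies $[j_Ef]_{N,\Lambda\rho}\le2\|f\|_{N,\rho}$.
2. Every jet with $[F]_{N,\rho}<\infty$ has an extension $f$, depending linearly on $F$, with $\|f\|_{N,C\rho}\le C[F]_{N,\rho}$.
3. Let $\mathfrak N$ be a non-quasianalytic weight matrix. A jet $F$ extends to $\mathcal B^{\{\mathfrak N\}}$ (respectively $\mathcal B^{(\mathfrak N)}$) if and only if $[F]_{N,\rho}<\infty$ for some (respectively all) $N\in\mathfrak N$ and $\rho>0$. It extends to $\mathcal E^{[\mathfrak N]}(\mathbb R^n)$ if and only if the corresponding condition holds on each compact subset of $E$.

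For $E=\{0\}$ this describes the image of the Borel map of every such class. Section 7 gives a quasianalytic counterpart.

**Corollary B (two-point principle).** Let $N$ be non-quasianalytic. Suppose that for all $a,b\in E$ the restriction of $F$ to $\{a,b\}$ has an extension with $\|\cdot\|_{N,\rho}\le1$. Then $F$ has an extension with $\|f\|_{N,C\rho}\le C$.

### 1.4. The exact loss of regularity

Define
$$\omega_N(r)=\sup_k\log\frac{r^k}{N_k}=\sum_j\log^+\frac r{\nu_j},\qquad \kappa_N(r)=\int_1^\infty\frac{\omega_N(ru)}{u^2}\,du,\qquad \widehat N_p=\sup_{r>0}r^pe^{-\kappa_N(r)}.$$
Variants of $\widehat N$ appear in work on the Borel problem [Cs, NRS].

**Theorem C.**

1. Let $N$ be non-quasianalytic. Every jet with $|F|_{\widehat N,\rho}<\infty$ has an extension $f$, depending linearly on $F$, with $\|f\|_{N,C\rho}\le C|F|_{\widehat N,\rho}$.
2. Let $\mathfrak M,\mathfrak N$ be weight matrices, with $\mathfrak N$ non-quasianalytic. For either type, the following are equivalent.

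   (a) $\mathcal E^{[\mathfrak M]}(E)\subseteq j_E\mathcal E^{[\mathfrak N]}(\mathbb R^n)$ for every $n$ and every closed $E\subseteq\mathbb R^n$.

   (b) This inclusion holds for one non-empty compact set in one dimension $n$.

   (c) For every $M\in\mathfrak M$ there is $N\in\mathfrak N$ (Roumieu type), or for every $N\in\mathfrak N$ there is $M\in\mathfrak M$ (Beurling type), such that for some $L\ge1$
$$\kappa_N(r)\le\omega_M(Lr)+L\qquad(r>0).\tag{1}$$

So an ultradifferentiable Borel theorem always implies the corresponding Whitney theorem.

**Corollary D.** Let $\omega,\sigma$ be weight functions, with $\omega$ non-quasianalytic. For either type, $\mathcal E^{[\sigma]}(E)\subseteq j_E\mathcal E^{[\omega]}(\mathbb R^n)$ holds for all closed $E$ (equivalently, for one non-empty compact $E$) if and only if (S) holds.

This answers Rainer's question affirmatively, without assuming concavity.

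**Corollary E.** Let $N$ be non-quasianalytic. For either type, $j_E:\mathcal E^{[N]}(\mathbb R^n)\to\mathcal E^{[N]}(E)$ is onto for all closed $E$ (equivalently, for one non-empty compact $E$) if and only if $(\gamma_1)$ holds.

For a point this is Petzsche's theorem [Pe]. It covers, for example, $N_k=\exp(k^s)$ for every $s>1$. None of these sequences has moderate growth.

### 1.5. Method

The main tool is Lemma 1. It shows that $P_{a,d}$ approximates every function of the class, with all derivatives, up to the error $U_k(d)$. Its proof iterates Hestenes' reflection [He] with doubling orders. For flat functions it reduces to an estimate of Bang's type [Ba].

The error $U_k(d)$ is preserved, up to a factor $C^k$, under multiplication by cutoff functions at scale $d$. This is why no regularity is lost and no moderate growth is needed. The cutoffs are the classical infinite convolutions [Hö, §1.3], used as in [Br, CC]. Letting the degree of a Taylor polynomial depend on the distance to $E$ is an idea of Dyn'kin [Dy].

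## 2. A weighted Taylor formula

In §§2–5, $N$ is non-quasianalytic. The function $\delta$ is continuous, equals $\ell$ on $[0,\nu_1]$, and then decreases strictly to $0$. Hence $r(d)=0$ for $d\ge\ell$, while $r(d)>\nu_1$ and $\delta(r(d))=d$ for $d<\ell$. Also $r(d)\to\infty$ as $d\to0$.

Put
$$A_k(d)=\prod_{j=1}^k\max(r(d),\nu_j).$$
Then $A_k$ is non-increasing in $d$, $U_k$ is non-decreasing in $d$, and $U_k(d)=N_k$ for $d\ge\ell$. For fixed $d$,
$$U_k=U_0A_k\le N_k,\qquad A_iA_k\le A_{i+k},\qquad A_iU_k\le U_{i+k}.\tag{2}$$
Since $1/\max(r(d),\nu_j)\le d$ for every $j$, we also have
$$U_k(d)\le N_{k+2}\,d^2.\tag{3}$$

### Definition of the weights

For $m\ge1$ let $c_{m,j}$, $m\le j<2m$, be the Lagrange coefficients with $Q(0)=\sum_jc_{m,j}Q(j)$ for all polynomials $Q$ of degree $<m$. Explicitly,
$$c_{m,j}=(-1)^{j-m}\frac mj\binom{2m-1}m\binom{m-1}{j-m},\qquad\text{so}\qquad\sum_j|c_{m,j}|\le8^m.$$

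For $d\ge\ell$ set $w_k(d)=0$ for all $k$. For $d<\ell$ put $r=r(d)$ and
$$m_0=\#\{j:\nu_j<r\},\quad m_i=2^im_0,\quad h_i=\frac{2m_i}{\max(r,\nu_{m_i})},\quad d_0=d,\quad d_{i+1}=d_i-h_i.$$
Let $I$ be the first index with $d_I\le2h_I$. It exists. Otherwise $\sum_ih_i\le d$, whereas grouping the terms of $\delta(r)$ dyadically gives
$$d\le\delta(r)\le\tfrac12h_0+\tfrac12\sum_ih_i<\sum_ih_i.$$

For $i<I$ and $m_i\le j<2m_i$ put $\lambda_{ij}=1-jh_i/(m_id_i)$. Then
$$0<\lambda_{ij}\le d_{i+1}/d_i,\qquad(1-\lambda_{ij})d_i\le2h_i.\tag{4}$$
Define
$$w_k(d)=\prod_{i<I}\ \sum_{j=m_i}^{2m_i-1}c_{m_i,j}\lambda_{ij}^k\quad(k<m_I),\qquad w_k(d)=0\quad(k\ge m_I).$$
Since $\lambda_{ij}^k$ is a polynomial of degree $k$ in $j$, we have $w_k(d)=1$ for $k<m_0$. In particular, for each $k$, $w_k(d)=1$ for all small $d$.

For a function $g$, the polynomial $P_{a,d}g$ is formed from the jet of $g$ at $a$.

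**Lemma 1.** Let $g$ be smooth with $|\partial^\alpha g|\le\Lambda^{-|\alpha|}N_{|\alpha|}$ on $B(a,d)$ for all $\alpha$. Then
$$|\partial^\alpha(g-P_{a,d}g)|\le U_{|\alpha|}(d)\quad\text{on }B(a,d)$$
for all $\alpha$. If $d<\ell$, the bound holds with an additional factor $\frac12$.

*Proof.* The case $d\ge\ell$ is trivial. Let $d<\ell$ and $a=0$. Write $|u|_{k,i}=\max_{|\alpha|=k}\sup_{B(0,d_i)}|\partial^\alpha u|$, and set
$$H_iu(x)=\sum_jc_{m_i,j}\,u(\lambda_{ij}x)\quad(i<I),\qquad H_Iu=T_0^{<m_I}u.$$
Then $P_{0,d}=H_0H_1\cdots H_I$, and $H_i$ fixes all polynomials of degree $<m_i$. By (4),
$$|H_iu|_{k,i}\le8^{m_i}|u|_{k,i+1}\qquad(i<I).\tag{5}$$
We claim that
$$|g-H_ig|_{k,i}\le(88/\Lambda)^{m_i}U_k(d)\qquad(i\le I,\ k\ge0).\tag{6}$$
Write $m=m_i$ and $R=\max(r,\nu_m)$, so that $2h_i=4m/R$.

*Case $k\ge m$.* Here $U_k(d)=N_k$, and the left side of (6) is at most $(1+8^m)\Lambda^{-k}N_k\le(9/\Lambda)^mN_k$.

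*Case $k<m$.* Let $|\alpha|=k$ and $|x|\le d_i$. If $i<I$, put $u=g-T_x^{<m}g$. Then $g-H_ig=u-H_iu$ and $\partial^\alpha u(x)=0$. By (4), the points $\lambda_{ij}x$ lie within $2h_i$ of $x$. Taylor's formula at $x$ therefore gives
$$|\partial^\alpha(g-H_ig)(x)|\le8^m\Lambda^{-m}N_m\frac{(4m/R)^{m-k}}{(m-k)!}\le\Big(\frac{32e}\Lambda\Big)^mN_mR^{k-m}.$$
If $i=I$, the same bound follows from Taylor's formula at $0$, because $d_I\le2h_I$. Finally,
$$N_mR^{k-m}=N_k\prod_{k<j\le m}\frac{\nu_j}R\le U_k(d),$$
since $R\ge\max(r,\nu_j)$ for $j\le m$ and $\nu_j\ge r$ for $j>m$. As $32e<88$, this proves (6).

Now telescope:
$$g-P_{0,d}g=\sum_{i=0}^IH_0\cdots H_{i-1}(g-H_ig).$$
Since $m_0+\dots+m_{i-1}<m_i$, (5) and (6) give
$$|g-P_{0,d}g|_{k,0}\le\sum_{i=0}^I(704/\Lambda)^{m_i}U_k(d)\le\tfrac12U_k(d).\qquad\blacksquare$$

**Proof of Theorem A(1).** Forming weighted Taylor polynomials commutes with dilations of $\mathbb R^n$. A dilation multiplies the parameter $\rho$ by the same factor in all our norms. So we may assume $\rho=1/\Lambda$. Apply Lemma 1 at $(a,d)$ and at $(b,t)$, and use $U_k(t)\le U_k(d)$. ∎

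## 3. Gluing

**Lemma 2.** Let $X\subseteq\mathbb R^n$ be non-empty and $d,\eta>0$. There is a smooth $\psi$ with $0\le\psi\le1$, equal to $1$ on $\{\operatorname{dist}(\cdot,X)\le\eta\}$ and supported in $\{\operatorname{dist}(\cdot,X)\le3\eta\}$, such that
$$|\partial^\alpha\psi|\le(nd/\eta)^{|\alpha|}A_{|\alpha|}(d).$$

*Proof.* Put $\epsilon_j=\eta/(nd\max(r(d),\nu_j))$, so that $\sum_jn\epsilon_j\le\eta$. Let $\mu$ be the infinite convolution of the uniform probability measures on the cubes $[-\epsilon_j,\epsilon_j]^n$. It is supported in $B(0,\eta)$.

A first partial derivative of the $j$-th factor has total variation $1/\epsilon_j$. Placing one derivative on each of the first $|\alpha|$ factors shows that $\partial^\alpha\mu$ has total variation at most $(\epsilon_1\cdots\epsilon_{|\alpha|})^{-1}$. Take $\psi=\mathbf 1_{\{\operatorname{dist}(\cdot,X)\le2\eta\}}*\mu$. ∎

**Lemma 3.** Let $F$ be a jet on $E$. Let $Q_{a,d}$ ($a\in E$, $d>0$) be polynomials with the following properties.

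- (G1) $Q_{a,d}=0$ for $d\ge\ell$. For each $a$ and $\alpha$, $\partial^\alpha Q_{a,d}(a)=F^\alpha(a)$ for all small $d$.
- (G2) $|\partial^\alpha(Q_{a,d}-Q_{b,t})|\le KU_{|\alpha|}(d)$ on $B(a,d)\cap B(b,t)$, for all $\alpha$, $a,b\in E$ and $t\le d$.

Then $F$ has an extension $f$, depending linearly on the family $(Q_{a,d})$, with $\|f\|_{N,C}\le CK$, where $C=C(n)$.

*Proof.* Taking $d$ large in (G2) gives
$$|\partial^\alpha Q_{b,t}|\le KN_{|\alpha|}\quad\text{on }B(b,t).\tag{7}$$

*Step 1: a partition of unity.* Let $s(x)=\operatorname{dist}(x,E)$. Choose a maximal family of points $x_i\notin E$ such that the balls $B(x_i,s_i/20)$ are disjoint, where $s_i=s(x_i)$. The family is countable.

By maximality, each $x\notin E$ satisfies $|x-x_i|\le(s(x)+s_i)/20$ for some $i$. Since $s$ is $1$-Lipschitz, this gives $|x-x_i|\le2s_i/19<s_i/9$. Moreover,
$$x\in B(x_i,s_i/3)\quad\Longrightarrow\quad2s_i\le3s(x)\le4s_i.\tag{8}$$
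Comparing volumes shows that the balls $B(x_i,s_i/3)$ form a locally finite family in $\mathbb R^n\setminus E$, and that each point lies in at most $n_0=n_0(n)$ of them.

Let $\psi_i$ be given by Lemma 2 with $X=\{x_i\}$, $\eta=s_i/9$ and $d=4s_i$. Put $\phi_i=\psi_i\prod_{j<i}(1-\psi_j)$. Then $\sum_i\phi_i=1$ off $E$. Near a point $x\notin E$, each $\phi_i$ has at most $n_0$ non-constant factors. By (8), (2) and the Leibniz rule,
$$|\partial^\alpha\phi_i(x)|\le(36nn_0)^{|\alpha|}A_{|\alpha|}(3s(x)).\tag{9}$$

*Step 2: the extension.* Let $a_i\in E$ be a point nearest to $x_i$. Define $f=\sum_i\phi_iQ_{a_i,2s_i}$ off $E$, and $f=F^0$ on $E$. Put $f^\alpha=\partial^\alpha f$ off $E$ and $f^\alpha=F^\alpha$ on $E$. We claim that
$$|f^\alpha(x)-\partial^\alpha Q_{a,d}(x)|\le C^{|\alpha|+1}KU_{|\alpha|}(d)\qquad(a\in E,\ |x-a|\le d/3).\tag{10}$$

For $x\in E$, use (G2) with $b=x$ and $t$ small.

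For $x\notin E$, let $s=s(x)$, let $\hat x\in E$ be nearest to $x$, and put $Q=Q_{\hat x,3s}$. If $x\in\operatorname{supp}\phi_i$, then $|x-a_i|\le2s_i\le3s$. So (G2) gives
$$|\partial^\beta(Q_{a_i,2s_i}-Q)(x)|\le KU_{|\beta|}(3s)\quad\text{for all }\beta.$$
Near $x$ we have $f-Q=\sum_i\phi_i(Q_{a_i,2s_i}-Q)$. By (9) and the last inequality in (2),
$$|\partial^\alpha(f-Q)(x)|\le n_0(1+36nn_0)^{|\alpha|}KU_{|\alpha|}(3s).$$
Since $3s\le d$, (G2) also gives $|\partial^\alpha(Q-Q_{a,d})(x)|\le KU_{|\alpha|}(d)$. This proves (10).

*Step 3: smoothness and bounds.* Taking $d$ large in (10) gives $|f^\alpha|\le C^{|\alpha|+1}KN_{|\alpha|}$ on $\mathbb R^n$.

Fix $a\in E$ and $\alpha$, and let $x\to a$ with $d=3|x-a|$. By (10) and (3), and then by (7) and (G1),
$$f^\alpha(x)=\partial^\alpha Q_{a,d}(x)+O(d^2)=F^\alpha(a)+\sum_{|\beta|=1}F^{\alpha+\beta}(a)(x-a)^\beta+O(d^2).$$
So every $f^\alpha$ is differentiable on all of $\mathbb R^n$, with partial derivatives $f^{\alpha+\beta}$, $|\beta|=1$. Hence $f$ is smooth and $\partial^\alpha f=f^\alpha$. ∎

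**Proof of Theorem A(2).** Dilate so that $\rho=1$, and apply Lemma 3 to $Q_{a,d}=P_{a,d}F$. ∎

**Proof of Corollary B.** Each inequality in (W) involves only two points. So Theorem A(1) gives $[F]_{N,\Lambda\rho}\le2$. Now apply Theorem A(2). ∎

## 4. Beurling classes and local classes

Let $\mathfrak N$ be non-quasianalytic, and write $\|\cdot\|_i=\|\cdot\|_{N^{(1/i)},1/i}$.

The class $\mathcal B^{(\mathfrak N)}$ contains probability densities $\theta$ with arbitrarily small support. Indeed, fix $\epsilon>0$. Lemma 2 with $X=\{0\}$ and $d$ small, together with $A_k\le N_k/U_0$, gives probability densities $\theta_i$ supported in $B(0,2^{-i}\epsilon)$ with $\|\theta_i\|_i<\infty$. Their infinite convolution $\theta$ is supported in $B(0,\epsilon)$ and satisfies $\|\theta\|_i\le\|\theta_i\|_i$ for all $i\geq1$.

**Lemma 4.** Let $N\in\mathfrak N$, $\|g\|_{N,\rho}<\infty$ and $j_Eg=0$. Then $g$ is a limit, in the norm $\|\cdot\|_{N,8n\Lambda\rho}$, of functions in $\mathcal B^{(\mathfrak N)}$ that vanish near $E$.

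*Proof.* We may assume $\rho=1/\Lambda$ and $\|g\|_{N,\rho}\le1$. By Lemma 1, $|\partial^\alpha g|\le U_{|\alpha|}(d)$ within distance $d$ of $E$.

Take $\psi$ from Lemma 2 with $X=E$ and $\eta=d/3$. By (2), $|\partial^\alpha(\psi g)|\le(4n)^{|\alpha|}U_{|\alpha|}(d)$. Hence, by (2) and (3),
$$\|\psi g\|_{N,8n}\le\sup_k2^{-k}U_k(d)/N_k\to0\qquad(d\to0).$$

For fixed $d$, the function $u=(1-\psi)g$ vanishes within distance $d/3$ of $E$, and $\|u\|_{N,4n}<\infty$. For $\theta$ as above with small support, $u*\theta$ belongs to $\mathcal B^{(\mathfrak N)}$ and vanishes near $E$.

As the support of $\theta$ shrinks, each derivative of $u*\theta$ converges uniformly to that of $u$. The derivatives of order $\ge k$ contribute at most $2^{1-k}\|u\|_{N,4n}$ to $\|u*\theta-u\|_{N,8n}$. So this norm tends to $0$. ∎

**Proof of Theorem A(3).** For $\mathcal B^{[\mathfrak N]}$, necessity follows from part (1). Sufficiency in the Roumieu case follows from part (2).

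In the Beurling case we use a Mittag-Leffler argument. Part (2) gives extensions $f_i$ of $F$ with $\|f_i\|_i<\infty$. The functions $g_i=f_{i+1}-f_i$ satisfy $j_Eg_i=0$ and $\|g_i\|_i<\infty$. By Lemma 4 there are $v_i\in\mathcal B^{(\mathfrak N)}$ with $j_Ev_i=0$ and
$$\|g_i-v_i\|_{N^{(1/i)},\,8n\Lambda/i}\le2^{-i}.$$
For every $k$,
$$f:=f_1+\sum_{i\ge1}(g_i-v_i)=f_k-\sum_{i<k}v_i+\sum_{i\ge k}(g_i-v_i).$$
Thus $\|f\|_{N^{(1/k)},\,8n\Lambda/k}<\infty$ for all $k$. So $f\in\mathcal B^{(\mathfrak N)}$, and $j_Ef=F$.

For the local classes, the functions $\chi_z=\mathbf 1_{z+[0,1)^n}*\theta$, $z\in\mathbb Z^n$, form a locally finite partition of unity in $\mathcal B^{(\mathfrak N)}$. All our function classes are algebras, because $N_iN_k\le N_{i+k}$. Hence a function in $\mathcal E^{[\mathfrak N]}(\mathbb R^n)$ agrees near any compact set with one in $\mathcal B^{[\mathfrak N]}$. This gives necessity.

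Conversely, let $f_z\in\mathcal B^{[\mathfrak N]}$ extend the restriction of $F$ to $E\cap\operatorname{supp}\chi_z$, with $f_z=0$ if this set is empty. Then $\sum_z\chi_zf_z\in\mathcal E^{[\mathfrak N]}(\mathbb R^n)$ extends $F$. ∎

## 5. Proof of Theorem C

Put $q(r)=r\delta(r)=\sum_j\min(1,r/\nu_j)$. This function increases continuously and strictly from $0$ to $\infty$. From
$$\int_1^\infty\log^+(vu)\,u^{-2}\,du=\log^+v+\min(1,v)$$
we obtain
$$\kappa_N=\omega_N+q,\qquad r\kappa_N'(r)=q(r).\tag{11}$$
Let $p(d)=\lfloor q(r(d))\rfloor$. This is non-increasing in $d$, vanishes exactly for $d\ge\ell$, and tends to $\infty$ as $d\to0$.

**Lemma 5.** If $0<t\le d$, $p(d)\le j\le p(t)$ and $0\le k\le j$, then
$$\widehat N_j\frac{t^{j-k}}{(j-k)!}\le3U_k(d).$$

*Proof.* If $j=0$, then $d\ge\ell$ and $\widehat N_0=1=U_0(d)$. Let $j\ge1$, so that $t<\ell$. Choose $r\in[r(d),r(t)]$ with $j\le q(r)<j+1$.

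By (11), the supremum defining $\widehat N_j$ is attained at the point $r_j\le r$ where $q(r_j)=j$. At most $j$ of the $\nu_i$ are $\le r$, so $u\mapsto u^je^{-\omega_N(u)}$ is non-decreasing on $(0,r]$. Therefore
$$\widehat N_j=e^{-j}r_j^je^{-\omega_N(r_j)}\le e^{-j}r^je^{-\omega_N(r)}.$$
Since $r\ge r(d)$,
$$r^ke^{-\omega_N(r)}=r^k\prod_{i\ge1}\frac{\nu_i}{\max(r,\nu_i)}\le N_k\prod_{i>k}\frac{\nu_i}{\max(r,\nu_i)}\le U_k(d).$$
Since $r\le r(t)$, we have $t\le\delta(r)$. Hence $rt<j+1$, and $(rt)^{j-k}/(j-k)!\le e^{j+1}$. Combining the three estimates gives the bound $e\,U_k(d)$. ∎

**Proof of Theorem C(1).** We may assume $\rho=1/3$ and $|F|_{\widehat N,1/3}\le1$. We apply Lemma 3 to $Q_{a,d}=T_a^{<p(d)}F$. Condition (G1) is clear.

Let $t\le d$, $x\in B(a,d)\cap B(b,t)$, $p=p(d)$ and $k=|\alpha|$. Then $|a-b|+|x-b|\le3d$. If $k<p$, expanding at $b$ and using Lemma 5 gives
$$|\partial^\alpha(T_a^{<p}F-T_b^{<p}F)(x)|\le3^{-p}\widehat N_p\frac{(|a-b|+|x-b|)^{p-k}}{(p-k)!}\le3U_k(d).$$
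If $k\ge p$, the left side vanishes. Again by Lemma 5,
$$|\partial^\alpha(T_b^{<p(t)}F-T_b^{<p}F)(x)|\le\sum_{\max(p,k)\le j<p(t)}3^{-j}\widehat N_j\frac{t^{j-k}}{(j-k)!}\le\tfrac92U_k(d).$$
So (G2) holds with $K=8$. ∎

For necessity we test on exponentials.

**Lemma 6.** Let $z>0$, and let $f\in C^\infty(\mathbb R)$ satisfy $f^{(k)}(0)=z^k$ for all $k$. Then
$$\exp\kappa_N\Big(\frac z{e\Lambda\rho}\Big)\le3\|f\|_{N,\rho}.$$

*Proof.* By dilation we may assume $\rho=1/(e\Lambda)$. Let $K=\|f\|_{N,\rho}<\infty$, and put
$$k=\#\{j:\nu_j<\Lambda z\},\qquad N'_j=\frac{N_{k+j}}{N_k},\qquad\ell'=\sum_{j>k}\frac1{\nu_j},\qquad u=K(e\Lambda)^{-k}N_k.$$
The function $g(x)=f^{(k)}(x)-z^ke^{zx}$ is flat at $0$. Let $0<d<\ell'$. Since $z^j\le\Lambda^{-j}N'_j$, we have
$$|g^{(j)}|\le(u+z^ke^{zd})\Lambda^{-j}N_j'\quad\text{on }[-d,d].$$
Lemma 1 for the weight sequence $N'$ gives $|g(d)|\le\frac12(u+z^ke^{zd})$. As $|f^{(k)}(d)|\le u$, it follows that $z^ke^{zd}\le3u$. Letting $d\to\ell'$ gives
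$$\log(3K)\ge\sum_{j\le k}\Big(1+\log\frac{\Lambda z}{\nu_j}\Big)+\sum_{j>k}\frac z{\nu_j}.$$
The $j$-th term is at least $\log^+(z/\nu_j)+\min(1,z/\nu_j)$. By (11), the right side is at least $\kappa_N(z)$. ∎

**Proof of Theorem C(2).** The implication (a)⇒(b) is trivial.

*(b)⇒(c).* Translate the compact set so that $0\in E\subseteq\{x_1\le0\}$. For $z>0$ let $F_z=j_E(e^{zx_1})$. Taylor's formula in the half-space gives, for every $M\in\mathfrak M$ and $\rho>0$,
$$|F_z|_{M,\rho}\le\sup_p\frac{z^p}{\rho^pM_p}=e^{\omega_M(z/\rho)}<\infty.$$

Let $Z(N,\rho',i)$ be the set of jets on $E$ that have an extension with $\|f\|_{N,\rho'}\le i$. It is convex and symmetric. By the Arzelà–Ascoli theorem it is closed under pointwise limits of sequences. Since $E$ is compact, the extensions in (b) can be taken in $\mathcal B^{[\mathfrak N]}$.

- In the Roumieu case, fix $M$. The Banach space $\{F:|F|_{M,1}<\infty\}$ is covered by the sets $Z(N^{(i)},i,i)$, $i\ge1$.
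- In the Beurling case, fix $N$. The Fréchet space $\mathcal E^{(\mathfrak M)}(E)$ is covered by the sets $Z(N,1,i)$, $i\ge1$.

By Baire's theorem, one of these sets contains a neighbourhood of $0$. So we obtain $M,N$, quantified as in (c), and constants $\rho,\rho',K$ such that every $F_z$ has an extension with
$$\|f\|_{N,\rho'}\le Ke^{\omega_M(z/\rho)}.$$
Restrict $f$ to the $x_1$-axis and apply Lemma 6. This gives $\kappa_N(z/(e\Lambda\rho'))\le\omega_M(z/\rho)+\log(3K)$ for all $z>0$, which implies (1).

*(c)⇒(a).* By log-convexity, $M_p=\sup_rr^pe^{-\omega_M(r)}$. So (1) implies $M_p\le e^LL^p\widehat N_p$.

Suppose $|F|_{M,\rho}<\infty$ on a compact subset of $E$. Then $|F|_{\widehat N,L\rho}<\infty$ there. By Theorems C(1) and A(1), $[F]_{N,\Lambda CL\rho}<\infty$ there. Since $L$ does not depend on $\rho$, Theorem A(3) gives (a) for both types. ∎

## 6. Proofs of Corollaries D and E

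As in [R1], a *weight function* is a continuous increasing $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ such that $\omega(2t)=O(\omega(t))$, $\log t=o(\omega(t))$, and $\varphi(s)=\omega(e^s)$ is convex. Without changing the classes or condition (S), we may assume that weight functions vanish on $[0,1]$.

Let $\varphi^*(u)=\sup_{s\ge0}(su-\varphi(s))$. The sequences $W_k^{(\xi)}=\exp(\varphi^*(\xi k)/\xi)$ form a weight matrix $\mathfrak W$. We use the known identity $\mathcal E^{[\omega]}=\mathcal E^{[\mathfrak W]}$, valid for functions and for jets of both types ([RS1, Theorem 5.14], [R1, §6]). We also have
$$\xi\,\omega_{W^{(\xi)}}\le\omega\le2\xi\,\omega_{W^{(\xi)}}+C_\xi.\tag{12}$$
Indeed, $\varphi(s)=\sup_{u\ge0}(su-\varphi^*(u))$ for $s\ge0$, and $\xi\,\omega_{W^{(\xi)}}(e^s)$ is the same supremum taken over $u\in\xi\mathbb N$. Rounding $u$ down loses at most $\xi s=o(\varphi(s))$.

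**Proof of Corollary D.** Let $(S^{(\zeta)})_{\zeta>0}$ be the matrix of $\sigma$. By (12), $\kappa_{W^{(\xi)}}\le\kappa_\omega/\xi<\infty$, so $\mathfrak W$ is non-quasianalytic.

Suppose $\kappa_\omega\le c\sigma+c$. Then (12) gives
$$\kappa_{W^{(\xi)}}\le(2c\zeta/\xi)\,\omega_{S^{(\zeta)}}+C_{\xi,\zeta}.$$
So (1) holds whenever $2c\zeta\le\xi$. This is condition (c) of Theorem C for both types.

Conversely, suppose (1) holds for one pair $M=S^{(\zeta)}$, $N=W^{(\xi)}$. Then (12) gives $\kappa_\omega(r)\le(2\xi/\zeta)\sigma(Lr)+O(1)=O(\sigma(r))$. Now apply Theorem C(2). ∎

**Proof of Corollary E.** By (11), condition (1) with $M=N$ reads
$$q(r)\le\omega_N(Lr)-\omega_N(r)+L.$$
With $\Sigma(r)=\#\{j:\nu_j<r\}$, we have
$$\Sigma(r)\log L\le\omega_N(Lr)-\omega_N(r)\le\Sigma(Lr)\log L.$$

If (1) holds, take $r=\nu_k/L$. Then $(\nu_k/L)\sum_{j\ge k}1/\nu_j\le q(r)\le k\log L+L$, which gives $(\gamma_1)$.

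Conversely, suppose $(\gamma_1)$ holds with constant $c$, and let $k=\Sigma(r)$. Then $r\le\nu_{k+1}$, so
$$q(r)=k+r\sum_{j>k}1/\nu_j\le k+c(k+1).$$
Hence (1) holds with $L=e^{c+1}$. Apply Theorem C(2). ∎

## 7. The quasianalytic case

The construction of the weights, and the proof of Lemma 1 for them, used only that $r>\nu_1$ and $d\le\delta(r)$. If $N$ is quasianalytic, then $\delta\equiv\infty$. So we may run the construction with $d=1$ and any $r>\nu_1$. Call the resulting polynomials $P_a^rF$. Lemma 1 holds for them, with $r$ in place of $r(d)$ in the definition of $U_k$. In particular $U_0=e^{-\omega_N(r)}$.

**Proposition 7.** Let $N$ be a quasianalytic weight sequence and $E$ compact. A jet $F$ on $E$ extends to a function of class $\mathcal E^{\{N\}}$ on a neighbourhood of $E$ if and only if there are $K,\rho>0$ such that, for all $a,b\in E$, $r>\nu_1$ and $\alpha$,
$$|\partial^\alpha P_a^rF|\le K\rho^{|\alpha|}N_{|\alpha|}\quad\text{on }B(a,1/\rho),$$
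$$|P_a^rF-P_b^rF|\le Ke^{-\omega_N(r)}\quad\text{on }B(a,1/\rho)\cap B(b,1/\rho).$$

*Proof.* For large $\rho$, an extension satisfies $|\partial^\alpha f|\le K'(\rho/\Lambda)^{|\alpha|}N_{|\alpha|}$ within distance $1/\rho$ of $E$. Both conditions then follow from Lemma 1 after a dilation.

Conversely, let $r\to\infty$ along a fixed free ultrafilter on the positive integers. By the first condition and Arzelà–Ascoli, $P_a^rF$ converges with all derivatives on $B(a,1/\rho)$. The limit $f_a$ satisfies the same bounds. Since $m_0\to\infty$, the jet of $f_a$ at $a$ is that of $F$. By the second condition, the functions $f_a$ agree on overlaps. Together they define the required extension. ∎
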